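\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\diag}{\operatorname{diag}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Critical dimensions for non-divergence equations]{Critical dimensions for the boundary regularity of non-divergence elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how thin the complement of a domain in $\bR^n$ may be if its boundary is to be regular for all non-divergence operators with measurable coefficients and ellipticity ratio $\Lambda$. The smallest Hausdorff dimension of a non-polar compact set is exactly $n-1-1/\Lambda$. The supremum of the dimensions of polar sets is $2(\Lambda-1)/(\Lambda+1)$ in the plane, and $n-(2+o(1))n(n-1)^n\Lambda^{1-n}$ as $\Lambda\to\infty$ for every $n$. The upper bounds come from a growth lemma with Hausdorff content in place of measure, which also gives a Kellogg theorem and boundary H\"older estimates.
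\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with elliptic operators in non-divergence form
\begin{equation*}\label{ND}\tag{ND}
Lu=a_{ij}D_{ij}u,\qquad I\le (a_{ij}(x))\le \Lambda I,
\end{equation*}
in open subsets of $\bR^n$. Here $n\ge2$, $\Lambda>1$, and the symmetric matrix $(a_{ij})$ is only measurable. We ask how large, in terms of Hausdorff dimension, the complement of a domain $\Omega$ has to be for solutions of
\begin{equation*}\label{DP}\tag{DP}
Lu=f\quad\text{in }\Omega,\qquad u=g\quad\text{on }\partial\Omega
\end{equation*}
to attain their boundary values, uniformly in $L$.

For the Laplacian the answer is the single number $n-2$. Compact sets of smaller dimension are polar and those of larger dimension are not. By Kellogg's theorem, the irregular boundary points of any domain form a set of dimension at most $n-2$. Regular points are the same for all uniformly elliptic operators in divergence form \cite{LSW}. For \eqref{ND} this is false, as Miller \cite{Mi} showed. Wiener type tests have been given by Bauman \cite{Ba} and, for fully nonlinear equations, by Lee and Lee \cite{LL}, but their capacities are defined through the operator itself.

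Two classical size conditions apply to the whole class \eqref{ND}. Landis \cite[Chapter 1]{La} proved a growth lemma in terms of the capacity with kernel $|x|^{-\sigma}$, where
\[
\sigma:=(n-1)\Lambda-1 .
\]
It covers sets of dimension greater than $\sigma$, and it is void once $\Lambda\ge(n+1)/(n-1)$. The growth lemma of Krylov and Safonov \cite{KS} holds for every $\Lambda$, but it needs sets of positive Lebesgue measure. It leads to boundary estimates under the exterior measure condition; see \cite{CS,CDK}. Removable sets for Pucci's maximal operator, whose supersolutions are supersolutions for every $L$, were studied by Labutin \cite{Lab}. Our question concerns the minimal operator, since a single bad $L$ destroys regularity. Its supersolutions cannot be added to each other.

We show that the number $n-2$ splits into two critical dimensions. To our knowledge neither was known for any $\Lambda>1$, even in the plane.

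We need some notation. For a symmetric matrix $H$ let
\[
\cM(H):=\min_{I\le a\le\Lambda I}\tr(aH)=\tr H^+-\Lambda\tr H^- .
\]
For $K\ge0$, the class $S_K(\Omega)$ consists of the lower semicontinuous $u:\Omega\to(-\infty,\infty]$ such that $\cM(D^2\phi(x))\le K$ whenever a $C^2$ function $\phi$ touches $u$ from below at $x$. We write $S=S_0$. By Bony's maximum principle \cite{Lio}, $S_K$ contains every $u\in W^{2,n}_{\rm loc}$ with $Lu\le K$ a.e.\ for some $L$ as in \eqref{ND}. Hausdorff dimension and measure are denoted by $\dim$ and $\cH^s$. The content $\cH^s_\infty(E)$ is the infimum of $\sum(\diam E_i)^s$ over all countable covers of $E$. For a closed set $F$, the best constant in the growth lemma is
\[
\kappa(F;x,r):=\inf\Big\{\inf_{\bar B_r(x)}u\ :\ u\in S(B_{2r}(x)),\ 0\le u\le1,\ u=1\text{ on }F\cap\bar B_r(x)\Big\}.
\]

\begin{definition}
A compact set $E$ is \emph{polar} if there are an open ball $B\supset E$ and a nonnegative $u\in S(B)$, $u\not\equiv\infty$, with $u=\infty$ on $E$.

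A point $x_0$ of a closed set $F$ is \emph{regular} if for all $r,\eta>0$ there is $\delta\in(0,r)$ with the following property: every $u\in S(B_r(x_0))$ with $0\le u\le1$ and $u=1$ on $F\cap B_r(x_0)$ satisfies $u\ge1-\eta$ in $B_\delta(x_0)$. The set $F$ is \emph{uniformly regular} if $\kappa(F;x,r)$ has a positive lower bound over $x\in F$ and $0<r\le1$.
\end{definition}

For \eqref{DP} one takes $F=\bR^n\setminus\Omega$. If $v\le1$ is a subsolution in $\Omega$ which is nonpositive on $\partial\Omega$ near $x_0$, then $1-v_+$, extended by $1$, is one of the functions $u$ above. Thus regularity provides a modulus of continuity at $x_0$ that is independent of $L$, as in \cite{La}. The two critical dimensions are
\begin{align*}
d_*(n,\Lambda)&:=\inf\{\dim E: E\text{ is compact and not polar}\},\\
d^*(n,\Lambda)&:=\sup\{\dim E: E\text{ is compact and polar}\}.
\end{align*}
Our first theorem determines $d_*$ in all cases.

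\begin{theorem}\label{thm1}
We have $d_*(n,\Lambda)=d:=n-1-1/\Lambda$, and the infimum is attained. More precisely:

(i) Every compact set $E$ with $\cH^d(E)<\infty$ is polar and has no regular points.

(ii) There is a compact set of dimension $d$ all of whose points are regular. For every $s>d$ there is a nonempty uniformly regular compact set of dimension less than $s$.
\end{theorem}

Part (i) is a short deduction from the known potential theory of the $p$-Laplacian with $p=1+1/\Lambda$. The substance of the theorem is (ii), which says that no operator in the class \eqref{ND} gives a better bound.

For $k=1,\dots,n-1$ set
\[
a_k:=\frac{(n-k)\Lambda}{k},\qquad P_k(y):=(1+a_ky)^k(1-y)^{n-k}.
\]
Let $\eps_k$ be the unique $p\in(0,1)$ with $\int_0^1P_k'(y)y^{-p}\,dy=0$ (see Lemma \ref{lemA}), and let
\[
\eps=\eps(n,\Lambda):=\min_{1\le k\le n-1}\eps_k .
\]

\begin{theorem}\label{thm2}
Let $n-2\eps<s\le n$.

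(i) There are $c,q>0$, depending only on $n,\Lambda,s$, such that for every closed set $F$ and every ball,
\[
\kappa(F;x,r)\ge c\,\big(r^{-s}\cH^s_\infty(F\cap\bar B_r(x))\big)^q .
\]

(ii) The irregular points of any closed set form a set of dimension at most $n-2\eps$.

(iii) Let $\Omega$ be a bounded open set and $\theta_0>0$. Suppose that
\[
\cH^s_\infty(\bar B_r(x)\setminus\Omega)\ge\theta_0r^s\quad\text{for }x\in\partial\Omega,\ 0<r\le\diam\Omega,
\]
and put $\varrho=\dist(\cdot,\partial\Omega)$. There is $\beta_0=\beta_0(n,\Lambda,s,\theta_0)>0$ such that, for $0<\beta<\beta_0$, every solution $v\in W^{2,n}_{\rm loc}(\Omega)\cap C(\bar\Omega)$ of \eqref{DP} with $g=0$ satisfies
\[
\sup_\Omega\varrho^{-\beta}|v|\le N(n,\Lambda,s,\theta_0,\beta)\,\|\varrho^{2-\beta}f\|_{L^\infty(\Omega)} .
\]
\end{theorem}

We always have $n-2\eps<\min\{\sigma,n\}$ by Lemma \ref{lemA}. Hence the dimension required here is smaller than in both classical growth lemmas, for every $n$ and $\Lambda$. Parts (i) and (ii) cannot hold with a threshold below $d^*$, so the next theorem measures their sharpness.

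\begin{theorem}\label{thm3}
We have
\begin{equation}\label{bounds}
n-\frac{2n}{(n-1)\Lambda+1}\le d^*(n,\Lambda)\le n-2\eps(n,\Lambda).
\end{equation}
The two bounds coincide in the following cases:
\[
d^*(2,\Lambda)=2\,\frac{\Lambda-1}{\Lambda+1}\quad(\Lambda>1),\qquad
d^*(3,\Lambda)=3\,\frac{2\Lambda-1}{2\Lambda+1}\quad(1<\Lambda\le4).
\]
For every $n\ge2$ the upper bound is asymptotically exact:
\begin{equation}\label{asymp}
\lim_{\Lambda\to\infty}\Lambda^{n-1}\big(n-d^*(n,\Lambda)\big)=\lim_{\Lambda\to\infty}2\Lambda^{n-1}\eps(n,\Lambda)=2n(n-1)^n .
\end{equation}
\end{theorem}

In particular $n-2<d_*<d^*<n$. We do not determine $d^*$ exactly for a fixed $\Lambda$ when $n\ge4$, or when $n=3$ and $\Lambda>4$.

Let us describe the proofs and what they borrow. For Theorem \ref{thm2} we write a supersolution as a telescoping sum of its envelopes by paraboloids of opening $t=2^j$. Near a point where one term is not small, the contact set misses a half ball of radius almost $t^{-1/2}$. The complement of the contact set has measure $O(t^{-p})$ for every $p<\eps$, and counting the half balls gives the dimension $n-2\eps$.

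This decay of measure is the $W^{2,\eps}$ estimate, which goes back to Lin \cite{Lin}; see also \cite{CC,Mo}. Armstrong, Silvestre, and Smart \cite{ASS} used it with a covering argument to bound the dimension of singular sets of solutions. The method of integrating the Jacobian over all openings before optimizing is due to Nascimento and Teixeira \cite{NT}, who obtained from it the sharp Hessian exponent for $n=2$, and for $n=3$, $\Lambda\le4$. Proposition \ref{contact} is a version of their estimate. We claim no novelty for it, and we prove it in the form that we need. The weighted argument for Theorem \ref{thm2} (iii) is that of \cite[Theorem 3.5]{CS} and \cite[Proposition 4.1]{CDK}.

The sets in Theorem \ref{thm1} (ii) are products of a linear Cantor set and a cube. We show that the constant $\kappa$ does not deteriorate from one generation to the next. The lower bound in \eqref{bounds} comes from iterating a radial bump like the one in \cite{ASS}. For \eqref{asymp} with $n\ge3$ this is not enough. We recover almost all of the volume lost in the bump by a random lamination, whose length scales we control. For the use of laminates in elliptic regularity theory see \cite{AFS}.

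Section \ref{aux} collects elementary facts. Section \ref{secG} contains the growth lemma. The two families of examples are built in Sections \ref{secT} and \ref{secP}, and the theorems are proved in Section \ref{proofs}. The properties of $\eps$ are verified in the Appendix. The letters $N$ and $c$ denote positive constants which may change between occurrences.

\section{Auxiliary results}\label{aux}

The function $\cM$ is nondecreasing, positively homogeneous, and superadditive. Also
\[
\cM(H)+nt\le\cM(H+tI)\le\cM(H)+n\Lambda t\qquad(t\ge0).
\]
Hence $u\in S_K$ implies $u-\frac K{2n}|x-x_0|^2\in S$. We use the standard facts that $S_K$ is closed under minima and increasing limits.

We also use the following comparison principle. Let $u\in S(\Omega)$, $U\Subset\Omega$, and $\psi\in C^2(U)\cap C(\bar U)$. If $\cM(D^2\psi)\ge0$ in $U$ and $\psi\le u$ on $\partial U$, then $\psi\le u$ in $U$. Indeed, $u-\psi-\eta|x|^2$ has no finite interior minimum when $\eta>0$.

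\begin{lemma}\label{barrier}
Let $\Omega$ be a connected open set and $X\subset\Omega$ be compact. There is $c=c(n,\Lambda,X,\Omega)>0$ such that, for $0\le u\in S(\Omega)$ and $B_\rho(z)\subset X$,
\[
\inf_Xu\ge c\rho^\sigma\inf_{B_\rho(z)}u .
\]
In particular, $\{u<\infty\}$ is dense in $\Omega$ unless $u\equiv\infty$.
\end{lemma}

\begin{proof}
We have $\cM(D^2|x|^{-\sigma})=0$ for $x\ne0$. Suppose that $\rho\le R$ and $\bar B_{3R}(z)\subset\Omega$. Comparing $u$ with a multiple of $|x-z|^{-\sigma}-(3R)^{-\sigma}$ in $B_{3R}(z)\setminus\bar B_{\rho/2}(z)$, we get
\[
\inf_{B_{2R}(z)}u\ge c(\rho/R)^\sigma\inf_{B_\rho(z)}u .
\]
Fix a small $R=R(X,\Omega)$. Apply this inequality once with $\min\{\rho,R\}$, and then with $\rho=R$ along chains of balls of bounded length.
\end{proof}

\begin{lemma}\label{basic}
Let $F$ be closed.

(i) If $u\in S(B_{2r}(x))$, $0\le u\le1$, and $u=1$ on $F\cap\bar B_r(x)$, then
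\[
\sup_{\bar B_r(x)}(1-u)\le\big(1-\kappa(F;x,r)\big)\sup_{B_{2r}(x)}(1-u).
\]

(ii) If $x\in F$ and $\limsup_{r\to0}\kappa(F;x,r)>0$, then $x$ is regular.

(iii) A polar set has no regular points.

(iv) If closed sets $F_j$ decrease to $F$, then $\kappa(F;x,r)=\lim_j\kappa(F_j;x,r)$.
\end{lemma}

\begin{proof}
Let $M$ be the supremum on the right in (i). If $M>0$, apply the definition of $\kappa$ to $1-(1-u)/M$. Part (ii) follows by iterating (i) along radii with $r_{j+1}\le r_j/2$.

For (iii), let $u$ be as in the definition of a polar set. The functions $\min\{\eta u,1\}$ equal $1$ on the set. By Lemma \ref{barrier} they tend to $0$ on a dense set as $\eta\to0$.

In (iv), $\kappa$ is clearly nondecreasing in the set. Let $u$ compete in the definition of $\kappa(F;x,r)$. The open set $\{u>1-\eta\}$ contains $F_j\cap\bar B_r(x)$ for large $j$, and then $\min\{u/(1-\eta),1\}$ competes for $F_j$. Let $\eta\to0$.
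\end{proof}

\section{Contact sets and the growth lemma}\label{secG}

Let $Q=(-2,2)^n$. Let $w\in S_K(\bR^n)$ be $4$-periodic in each variable, with $0\le w\le1$. For $t\ge1$ define $\Gamma_t$ by requiring $\Gamma_t+\frac t2|x|^2$ to be the convex envelope of $w+\frac t2|x|^2$. Set $A_t:=\{w=\Gamma_t\}$.

The functions $\Gamma_t$ are periodic and nondecreasing in $t$, and $0\le\Gamma_t\le w$. The sets $A_t$ are closed and increase with $t$. If $b<w(x)$, then $b-\frac t2|\cdot-x|^2\le w$ for large $t$, by lower semicontinuity. Hence $\Gamma_t\to w$ at every point.

The first lemma is the familiar regularity of the envelope; compare \cite[Chapter 3]{CC}.

\begin{lemma}\label{envelope}
We have $\Gamma_t\in C^{1,1}$ and $-tI\le D^2\Gamma_t\le NtI$, where $N=N(n,\Lambda,K)$. Moreover, $\cM(D^2\Gamma_t)\le K$ a.e.\ on $A_t$, and
\begin{equation}\label{area}
|Q\setminus A_t|=\int_{Q\cap A_t}\big(\det(I+t^{-1}D^2\Gamma_t)-1\big)\,dx .
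\end{equation}
\end{lemma}

\begin{proof}
Put $W=w+\frac t2|x|^2$ and $G=\Gamma_t+\frac t2|x|^2$. Then $W\in S_{K'}$ with $K'=K+n\Lambda t$.

Suppose that an affine function $\ell\le W$ equals $W$ at $x_0$. Let $r=|y-x_0|>0$ and $h=(G-\ell)(y)$. By convexity, $W-\ell\ge G-\ell\ge h$ on a half space with $y$ on its boundary. This half space contains a ball of radius $r/2$ inside $B_{2r}(x_0)$. We apply Lemma \ref{barrier}, after scaling, to the nonnegative function
\[
W-\ell+\frac{K'}{2n}\big(16r^2-|x-x_0|^2\big)\in S(B_{4r}(x_0)).
\]
Evaluating at $x_0$ gives $h\le Ntr^2$.

Now let $x$ be arbitrary and let $\ell$ support $G$ at $x$. Since $W$ is lower semicontinuous and superlinear, $x$ is a convex combination $\sum\lambda_ix_i$ of points with $W(x_i)=\ell(x_i)$. Therefore
\[
0\le(G-\ell)(x+z)\le\sum\lambda_i(G-\ell)(x_i+z)\le Nt|z|^2 .
\]
This gives the first assertion. The second holds at each point of $A_t$ where $\Gamma_t$ has a second order Taylor expansion, because $\Gamma_t$ touches $w$ from below there.

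If $x\notin A_t$, then $G$ is affine on a segment with $x$ in its interior. So $\det D^2G=0$ a.e.\ outside $A_t$. On the other hand, $\int_Q\det(I+DV)\,dx=|Q|$ for every periodic Lipschitz vector field $V$. Taking $V=t^{-1}D\Gamma_t$ gives \eqref{area}.
\end{proof}

\begin{lemma}\label{algebra}
Let $0<p<\eps$. There are $\delta,\vartheta\in(0,1)$, depending only on $n,\Lambda,p$, such that
\[
J(H,\eta):=p\int_\eta^1\big(\det(I+yH)-1\big)y^{-p-1}\,dy\le\vartheta
\]
whenever $H\ge-I$, $\cM(H)\le\delta$, and $0\le\eta\le1$.
\end{lemma}

\begin{proof}
Since $p<1$, the function $J$ is continuous. The set $\{H\ge-I,\ \cM(H)\le1\}$ is compact. So it suffices to prove that $J<1$ when $\cM(H)\le0$.

If $H\le0$, then $J\le0$. Otherwise $H$ has $k$ positive eigenvalues, $1\le k\le n-1$. Let $-b\in[-1,0)$ be the mean of the other eigenvalues. The mean of the positive ones is at most $a_kb$. By the inequality of arithmetic and geometric means, $\det(I+yH)\le P_k(by)$. Hence
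\[
J(H,\eta)\le b^p\,p\int_{b\eta}^b(P_k-1)y^{-p-1}\,dy .
\]
By Lemma \ref{lemA} (i), $P_k-1$ is first positive and then negative on $(0,1)$. So the last integral is either nonpositive or at most the integral over $(0,b)$. By the same lemma and $P_k\ge0$,
\[
p\int_0^b(P_k-1)y^{-p-1}\,dy<1+p\int_b^1y^{-p-1}\,dy=b^{-p}.
\]
Thus $J<1$.
\end{proof}

\begin{proposition}[cf.\ \cite{NT}]\label{contact}
For $0<p<\eps$ and $t\ge1$ we have $|Q\setminus A_t|\le Nt^{-p}$, where $N=N(n,\Lambda,K,p)$.
\end{proposition}

\begin{proof}
Take $\delta,\vartheta$ from Lemma \ref{algebra}. Put $t_0=\max\{1,K/\delta\}$ and
\[
\tau(x)=\inf\{t\ge t_0:x\in A_t\}\in[t_0,\infty].
\]
For $t'>t$ we have $\Gamma_{t'}=\Gamma_t$ on $A_t$, so their Hessians agree a.e.\ there. Thus there is a measurable matrix field $H$ on $\{\tau<\infty\}$ which, for each $t$, equals $D^2\Gamma_t$ a.e.\ on $A_t$. By Lemma \ref{envelope}, $H/\tau\ge-I$ and $\cM(H/\tau)\le\delta$ a.e.

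For $t>t_0$ we have $\{\tau<t\}\subset A_t\subset\{\tau\le t\}$. These sets differ by null sets for all but countably many $t$. Multiply \eqref{area} by $pt^{p-1}$ and integrate over $(t_0,T)$. Fubini's theorem and the substitution $y=\tau/t$ give
\[
\int_Q\big(\min\{\tau,T\}^p-t_0^p\big)\,dx=\int_{Q\cap\{\tau<T\}}\tau^pJ(H/\tau,\tau/T)\,dx\le\vartheta\int_Q\min\{\tau,T\}^p\,dx .
\]
We absorb the right side and let $T\to\infty$ to get $\int_Q\tau^p\,dx\le t_0^p|Q|/(1-\vartheta)$. Chebyshev's inequality completes the proof.
\end{proof}

\begin{lemma}[Growth lemma]\label{growth}
Let $n-2\eps<s\le n$, $E\subset\bar B_1$, and $h=\cH^s_\infty(E)>0$. If $u\in S(B_2)$, $0\le u\le1$, and $u=1$ on $E$, then $u\ge ch^q$ on $\bar B_1$. Here $c,q>0$ depend only on $n,\Lambda,s$.
\end{lemma}

\begin{proof}
Fix a smooth $\zeta\ge0$ which vanishes on $B_{5/4}$ and equals $1$ outside $B_{3/2}$. The function $w=\min\{u+\zeta,1\}$ equals $u$ in $B_{5/4}$ and equals $1$ in $B_2\setminus B_{3/2}$. Extend it by $1$ to $\bar Q$, and then periodically. We have $w\in S_K(\bR^n)$ with $K=K(n,\Lambda)$, so the results above apply.

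Choose $p<\eps$ and $\alpha>0$ such that
\[
\gamma:=p-(1+\alpha)(n-s)/2>0 .
\]
For $t\in\{1,2,4,\dots\}$ let
\[
f_t=\Gamma_{2t}-\Gamma_t,\qquad U_t=\{x\in\bar B_1:f_t(x)>t^{-\alpha}\}.
\]
We have $|D^2f_t|\le Nt$ by Lemma \ref{envelope}. Put $r=c_0t^{-(1+\alpha)/2}$ with a small $c_0(n,\Lambda)\in(0,1)$. If $x\in U_t$, then $f_t>0$ on the half ball
\[
\{y\in B_r(x):Df_t(x)\cdot(y-x)\ge0\}.
\]
Since $f_t=0$ on $A_t$, this half ball lies in $Q\setminus A_t$. By Proposition \ref{contact}, a $2r$-separated subset of $U_t$ has at most $Nt^{-p}r^{-n}$ points. Taking a maximal one, we obtain
\[
\cH^s_\infty(U_t)\le Nt^{-p}r^{s-n}\le Nt^{-\gamma}.
\]

As $h\le2^n$, there is a dyadic $T\in[1,Nh^{-1/\gamma}]$ such that
\[
\sum_{t\ge T}\cH^s_\infty(U_t)<h,\qquad\sum_{t\ge T}t^{-\alpha}\le\frac12,
\]
where the sums run over dyadic $t$. Some $x\in E$ therefore lies in no $U_t$ with $t\ge T$. At this point,
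\[
\Gamma_T(x)=w(x)-\sum_{t\ge T}f_t(x)\ge\frac12 .
\]
Since $D^2\Gamma_T\ge-TI$, we get $u=w\ge\Gamma_T\ge1/4$ on a half ball of radius $T^{-1/2}/4$ centered at $x$. Lemma \ref{barrier} now gives $u\ge cT^{-\sigma/2}\ge ch^{\sigma/(2\gamma)}$ on $\bar B_1$.
\end{proof}

\section{Thin regular sets}\label{secT}

In this section we write $x=(x_1,x_2,y)$ with $y\in\bR^{n-2}$; when $n=2$, read $y=0$. For a compact set $C\subset[0,1]$ put
\[
\hat C:=C\times\{0\}\times\bR^{n-2},\qquad\kappa(C):=\kappa(\hat C;0,1).
\]
All constants depend only on $n$ and $\Lambda$. The first lemma shows that shrinking $C$ costs only the planar exponent $\Lambda-1$, and not $\sigma$.

\begin{lemma}\label{shrink}
There is $c_1>0$ such that $\kappa(\eta C)\ge c_1\eta^{\Lambda-1}\kappa(C)$ for $0<\eta\le1/8$.
\end{lemma}

\begin{proof}
Let $u$ compete for $\kappa(\eta C)$, and let $r=(x_1^2+x_2^2)^{1/2}$. By scaling and translation in $y$, we have $u\ge\kappa(C)$ on $\{r\le\eta,\ |y|\le3/4\}$. Set
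\[
g=\tfrac12-|y|^2,\qquad Z=\{\eta<r<g\},\qquad\lambda=\frac rg,\qquad\psi=\int_\lambda^1t^{-\Lambda}e^{-bt}\,dt,
\]
where $b>0$ will be chosen. In $Z$ we have $0<\lambda<1$.

Let $e_r,e_\varphi$ be the polar frame in the $(x_1,x_2)$-plane, and let $\xi=e_r-\lambda Dg$. Then $\xi\perp e_\varphi$, $|\xi|\ge1$, and $D\lambda=\xi/g$. Moreover,
\begin{align*}
rg\,D^2\lambda&=e_\varphi\otimes e_\varphi-\lambda(e_r\otimes Dg+Dg\otimes e_r)-r\lambda D^2g+2\lambda^2Dg\otimes Dg\\
&=e_\varphi\otimes e_\varphi+O(\lambda).
\end{align*}
It follows that
\[
rg\,\lambda^\Lambda e^{b\lambda}D^2\psi=(\Lambda+b\lambda)\,\xi\otimes\xi-e_\varphi\otimes e_\varphi+O(\lambda),
\]
where the error does not depend on $b$. The value of $\cM$ on the right side is at least $(b-N)\lambda$. We fix $b=N$, so that $\cM(D^2\psi)\ge0$ in $Z$.

At a point of $\partial Z$, either $\psi=0$, or else $r=\eta$, $|y|\le3/4$, and $\psi\le\eta^{1-\Lambda}/(\Lambda-1)$. By comparison,
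\[
u\ge(\Lambda-1)\eta^{\Lambda-1}\kappa(C)\,\psi\quad\text{in }Z .
\]
The ball $B_{1/16}(e_1/4)$ lies in $Z$, and $\lambda<2/3$ there. So $\psi\ge c$ on this ball, and Lemma \ref{barrier} gives the result.
\end{proof}

\begin{proposition}\label{renew}
There are $\kappa_0>0$, $A\ge1$, and $m_0\ge8$ with the following properties. First, $\kappa([0,1])\ge\kappa_0$. Second, let $m\ge m_0$ be an integer and $\rho(m):=Am^{-\Lambda/(\Lambda-1)}$. Then $m\rho(m)\le1/8$, and $\kappa(C)\ge\kappa_0$ implies $\kappa(T_mC)\ge\kappa_0$, where
\[
T_mC:=\bigcup_{j=0}^{m-1}\Big(\frac jm+\rho(m)C\Big).
\]
\end{proposition}

\begin{proof}
Let $x_*=e_1/2$ and $B=B_{1/4}(x_*)$. On $\bar B$ define
\[
\phi=\tfrac1{16}-|x-x_*|^2-n\Lambda|x_2|\big(\tfrac14-|x_2|\big).
\]
Then $\phi\le\phi(x_*)=1/16$, $\phi\le0$ on $\partial B$, and $\cM(D^2\phi)=2(\Lambda-1)>0$ where $x_2\ne0$. The function $\phi_+$, extended by zero, is Lipschitz with constant $n\Lambda$. By Lemma \ref{barrier} there is $\kappa_0>0$ such that every $u\in S(B_2)$ with $u\ge\phi_+$ satisfies $u\ge\kappa_0$ on $\bar B_1$. Choose $A\ge1$ with
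\[
c_1\kappa_0A^{\Lambda-1}>4n\Lambda,
\]
and then $m_0\ge8$ such that $m\rho(m)=Am^{-1/(\Lambda-1)}\le1/8$ for $m\ge m_0$.

Let $u$ compete for $\kappa([0,1])$ or for $\kappa(T_mC)$. It is enough to show that $u\ge\phi_+$. If this fails, then $\mu:=\max_{\bar B}(\phi-u)$ is positive and is attained at some $\bar x\in B$. Since $\phi$ is a strict subsolution off $\{x_2=0\}$, we have $\bar x=(\bar x_1,0,\bar y)$. The function $v=1-u$ satisfies $v\le1-\phi_++\mu$ in $B_2$, with equality at $\bar x$. Hence
\begin{equation}\label{touch}
v(\bar x)\ge3/4,\qquad v(x)\le v(\bar x)+n\Lambda|x-\bar x|\quad\text{in }B_2 .
\end{equation}
In the case of $[0,1]$ this is impossible, because $v(\bar x)=0$.

In the other case, choose $z=(j/m,0,\bar y)$ with $0\le j<m$ and $|z-\bar x|\le1/m$. Then $\bar B_{1/m}(z)\subset\bar B_1$. By scaling and Lemma \ref{shrink},
\[
\gamma:=\kappa\big(\widehat{T_mC};z,1/m\big)\ge\kappa\big(m\rho(m)C\big)\ge\frac{c_1\kappa_0A^{\Lambda-1}}m>\frac{4n\Lambda}m .
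\]
But Lemma \ref{basic} (i) and \eqref{touch} give $v(\bar x)\le(1-\gamma)\big(v(\bar x)+3n\Lambda/m\big)$. This implies $\gamma\le4n\Lambda/m$, a contradiction.
\end{proof}

\section{Large polar sets}\label{secP}

Let $H$ be a symmetric matrix and $U$ be an open ball or cube. We call $\phi$ an \emph{$H$-bump in $U$} if $\phi\in C^{1,1}(\bR^n)$, $\phi\ge0$, $\phi=0$ outside $U$, and $\cM(H+D^2\phi)\le0$ a.e.\ in $U$. In that case $\lambda r^2\phi((x-z)/r)$ is a $\lambda H$-bump in $z+rU$, for $\lambda,r>0$.

Bumps can be nested. Suppose that $H+D^2\phi\le H'$ on $U'\subset U$ and that $\phi'$ is an $H'$-bump in $U'$. Then $\phi+\phi'$ is an $H$-bump in $U$, and $H+D^2(\phi+\phi')\le H'+D^2\phi'$ on $U'$.

\begin{lemma}\label{cantor}
Let $T>1$, $v>0$, and let $\phi$ be a $(-I)$-bump in $B_1$. Suppose that $-I+D^2\phi\le-TI$ on a family of disjoint balls in $B_1$, with radii at least $2T^{-1/2}$ and total volume at least $v|B_1|$. Then
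\[
d^*(n,\Lambda)\ge n-\frac{2\log(N(n)/v)}{\log T}.
\]
\end{lemma}

\begin{proof}
Put $\rho=T^{-1/2}$. The given balls contain $m\ge v\rho^{-n}/N(n)$ disjoint balls $B_{2\rho}(z_j)$. The similarities $\Phi_j(x)=z_j+\rho x$ map $\bar B_1$ onto disjoint subsets of $B_1$. Their attractor $E$ therefore has dimension $\log m/\log(1/\rho)$. It remains to show that $E$ is polar.

The function $\phi-\frac{T-1}2(4\rho^2-|x-z_j|^2)$ is concave in $B_{2\rho}(z_j)$ and nonnegative on the boundary. Hence $\phi\ge\frac32(T-1)\rho^2$ on $\Phi_j(\bar B_1)$. For a word $\omega$ in the letters $1,\dots,m$, let $\Phi_\omega$ be the corresponding composition, and set
\[
u_k=1-\frac{|x|^2}2+\sum_{0\le|\omega|\le k}\phi\circ\Phi_\omega^{-1}.
\]
Here $\phi\circ\Phi_\omega^{-1}$ is a $(-T^{|\omega|}I)$-bump in $\Phi_\omega(B_1)$. By nesting and induction, $\cM(D^2u_k)\le0$ a.e., and $D^2u_k\le-T^{k+1}I$ on $\Phi_\omega(B_1)$ when $|\omega|=k+1$.

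The increasing limit $u$ of the $u_k$ is thus a nonnegative element of $S(B_1)$. On $E$ each generation contributes at least $\frac32(T-1)\rho^2$, so $u=\infty$ there. Off $E$ the sum is locally finite.
\end{proof}

The basic example is radial. For $0<a\le(n-1)\Lambda$ and $T>1$, let
\begin{equation}\label{radial}
\phi_{a,T}(x)=\int_{\min\{|x|,1\}}^1r\big(\min\{r^{-a-1},T\}-1\big)\,dr,\qquad R=T^{-1/(a+1)}.
\end{equation}
The matrix $-I+D^2\phi_{a,T}$ equals $-TI$ in $B_R$. In the shell $R<|x|<1$ it equals $|x|^{-a-1}\diag(a,-1,\dots,-1)$, in any orthonormal frame whose first vector is $x/|x|$. So $\phi_{a,T}$ is a $(-I)$-bump in $B_1$.

To make use of the shell we need a one-sided form of the usual lamination step.

\begin{lemma}\label{split}
Let $U$ be a cube, $e$ a unit vector along one of its edges, $b>0$, and $0<\mu<1$. Let $1/\eta\ge4$ be an integer. There is a nonnegative $\phi\in C^{1,1}(\bR^n)$, vanishing outside $U$, with
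\[
D^2\phi\le(1-\mu)b\,e\otimes e+N(n)b\eta I\quad\text{a.e.}
\]
and with the following property. Divide $U$ into congruent cubes of relative side $\eta^3$. Apart from a proportion at most $N(n)\eta$, they belong to two families, on which $D^2\phi$ equals $(1-\mu)b\,e\otimes e$ and $-\mu b\,e\otimes e$, respectively. The proportions of these families are at most $\mu$ and $1-\mu$.
\end{lemma}

\begin{proof}
We may assume that $U=(0,1)^n$ and $e=e_1$. Let $g$ be the $1$-periodic $C^{1,1}$ function with $\min g=0$, $g''=1-\mu$ on $(0,\mu)$, and $g''=-\mu$ on $(\mu,1)$. Then $|g|,|g'|\le1$. Take $\chi\in C_0^\infty(U)$ with $0\le\chi\le1$, $\chi=1$ on $[\eta,1-\eta]^n$, and $|D^j\chi|\le N\eta^{-j}$ for $j=1,2$. The function $\phi=b\eta^4\chi\,g(x_1/\eta^2)$ satisfies
\[
D^2\phi=b\chi\,g''(x_1/\eta^2)\,e\otimes e+O(b\eta).
\]
Discard the small cubes which are not contained in $[\eta,1-\eta]^n$. Discard also those which are cut by one of the at most $2\eta^{-2}$ hyperplanes where $g''(x_1/\eta^2)$ jumps.
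\end{proof}

In the rest of this section $n\ge3$ and $\theta\in(1,2)$ are fixed, $\Lambda$ is large, and
\[
a:=\frac{\Lambda}{(n-1)\theta^2},\qquad H_0:=\diag(a,-1,\dots,-1).
\]
Constants now depend only on $n$ and $\theta$. The symbols $O$ and $o$ refer to $\Lambda\to\infty$.

\begin{lemma}\label{recycle}
There are an $H_0$-bump $\phi$ in $(0,1)^n$ and finitely many disjoint balls in $(0,1)^n$ on which $H_0+D^2\phi\le-\theta^2I$. Their radii are at least $\exp(-N\log^2\Lambda)$, and their total volume is at least $1-(n-1+o(1))a^{2-n}$.
\end{lemma}

\begin{proof}
\emph{Step 1: a random sequence of diagonal matrices.} Start from $H_0$. In round $j=1,2,\dots$ we update the entries $i=1,\dots,n$ in this order. The update $(j,i)$ replaces the $i$th entry, which is $\theta^{j-1}a$ or $-\theta^{j-1}$, by $\theta^ja$ or $-\theta^j$. With probability $1/\theta$ the sign is kept. Otherwise the sign is \emph{redrawn}, and it is then positive with probability $\nu:=1/(a+1)$. All choices are independent. A redrawn entry has mean zero, so the mean of the new entry equals the old entry.

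We stop with \emph{failure} as soon as $n-1$ entries are positive. We stop with \emph{success} at the end of a round $j\ge2$ if all entries are negative. In each round, all entries are redrawn and come out negative with probability at least $((1-1/\theta)/2)^n$. So there is $m=O(\log\Lambda)$ such that the probability of not stopping within $m$ rounds is at most $\Lambda^{-n}$.

To bound the probability of failure within $m$ rounds, we let the sequence run without stopping. Failure at $(j,i)$ requires that the $i$th entry is redrawn and comes out positive, while $n-2$ other entries are positive. There are two cases.

Suppose that the first entry has been redrawn at or before this update. Then all $n-1$ positive signs come from redrawing. This has probability at most $n\nu^{n-1}$ for each update, hence $O(\Lambda^{1-n}\log\Lambda)$ in total.

Otherwise $i\ne1$, and the first entry has kept its sign without being redrawn for $j$ rounds, which has probability $\theta^{-j}$. Of the remaining $n-2$ entries, $n-3$ must be positive. Each of them is positive with probability at most $(1-\theta^{-j})\nu$. Summing over $i$ and $j$, we get at most
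\begin{multline*}
(n-1)(n-2)\nu^{n-2}\sum_{j\ge1}(\theta^{-j}-\theta^{-j-1})(1-\theta^{-j})^{n-3}\\
\le(n-1)(n-2)\nu^{n-2}\int_0^1(1-y)^{n-3}\,dy=(n-1)\nu^{n-2}.
\end{multline*}
Thus success occurs within $m$ rounds with probability at least $1-(n-1+o(1))a^{2-n}$.

\emph{Step 2: realization by bumps.} Let $\eta=1/\lceil\Lambda^n\rceil$. We carry out the updates, until stopping or the end of round $m$, by nesting the functions of Lemma \ref{split}. Consider a cube on which the current matrix is $H$. For the update $(j,i)$ we take $e=e_i$ and $b=\theta^j(a+1)$, and we let $\mu$ be the probability of a positive outcome. On the two families of subcubes the new matrix is then exactly one of the two outcomes.

The larger outcome $H_+=H+(1-\mu)b\,e\otimes e$ has at most $n-1$ positive entries, each at most $\theta^ja$. It also has an entry which is at most $-\theta^{j-1}$. Hence
\[
\cM(H_++Nb\eta I)\le\theta^j\big(\Lambda\theta^{-2}-\Lambda\theta^{-1}+N\Lambda^2\eta\big)<0
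\]
for large $\Lambda$, so the added function is an $H$-bump.

The volume of the cubes with a given history is at most the probability of that history. The discarded cubes have total volume $O(m\eta)=O(\Lambda^{-n}\log\Lambda)$. So the successful cubes have volume at least $1-(n-1+o(1))a^{2-n}$. On them the matrix is at most $-\theta^2I$. Their sides are at least $\eta^{3nm}\ge\exp(-N\log^2\Lambda)$.

\emph{Step 3: from cubes to balls.} In each successful cube take the inscribed ball. Divide the cube into cubes of relative side $\eta$, discard those which meet the sphere, and repeat in those outside the ball. Each repetition covers a fixed proportion of what remains and discards a proportion $O(\eta)$. After $O(\log\Lambda)$ repetitions the uncovered proportion is $O(\Lambda^{-n}\log\Lambda)$. All radii are still at least $\exp(-N\log^2\Lambda)$.
\end{proof}

\begin{proposition}\label{large}
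For $n\ge3$ we have $\limsup_{\Lambda\to\infty}\Lambda^{n-1}(n-d^*(n,\Lambda))\le2n(n-1)^n$.
\end{proposition}

\begin{proof}
Start from the radial bump $\phi_{a_0,\theta}$ with $a_0=a/\theta^2$. Its shell has relative volume
\[
1-R^n\le n\theta^2a^{-1}\log\theta .
\]
In the shell, the matrix $H(x)=-I+D^2\phi_{a_0,\theta}(x)$ satisfies $|DH|\le N\Lambda^2$. Take the cubes of a grid of side $\Lambda^{-n-1}$ which lie in the shell. They cover it up to a set of volume $O(\Lambda^{-n-1})$.

Consider one such cube, with center $z$, and put $\tau=|z|^{-a_0-1}\ge1$. In an orthonormal frame whose first vector is $z/|z|$, we have on this cube
\[
H(x)\le\tau\diag(a_0,-1,\dots,-1)+N\Lambda^{1-n}I\le\tau\theta^{-1}H_0 .
\]
Fill the cube, up to a proportion $O(\Lambda^{-n-1})$, with cubes of side $\Lambda^{-2n-2}$ aligned with this frame. In each of them nest the $\tau\theta^{-1}H_0$-bump obtained from Lemma \ref{recycle} by scaling.

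We obtain a $(-I)$-bump $\phi$ in $B_1$ with $-I+D^2\phi\le-\theta I$ on finitely many disjoint balls. One of them has radius $r_0=R$. The others lie in the shell and have radii $r_i\ge\exp(-N\log^2\Lambda)$. Moreover $\sum_{i\ge0}r_i^n\ge1-\delta$, where
\[
\delta=(1+o(1))\,n(n-1)\theta^2a^{1-n}\log\theta=(1+o(1))\,\theta^{2n}n(n-1)^n\Lambda^{1-n}\log\theta .
\]
With $\gamma=\Lambda^{-1/2}$ we also have
\[
\sum_{i\ge0}r_i^{n-\gamma}\le1+(1-R^n)\exp(N\gamma\log^2\Lambda)\le1+N/\Lambda .
\]

Now nest copies of $\phi$ in these balls, for $k$ generations in all, and put $T=\theta^k$. The resulting matrix is at most $-TI$ on disjoint balls of radii $r_{i_1}\cdots r_{i_k}$. Their relative volume is at least $(1-\delta)^k$. Those of radius less than $2T^{-1/2}$ have relative volume at most
\[
(2T^{-1/2})^\gamma\Big(\sum_ir_i^{n-\gamma}\Big)^k\le2\big(\theta^{-\gamma/2}(1+N/\Lambda)\big)^k .
\]
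For large $\Lambda$ we have $\theta^{-\gamma/2}(1+N/\Lambda)\le1-c\Lambda^{-1/2}<1-\delta$. Hence, for large $k$, Lemma \ref{cantor} applies with $v=\frac12(1-\delta)^k$. Letting $k\to\infty$, we find
\[
n-d^*\le\frac{-2\log(1-\delta)}{\log\theta}=(2+o(1))\,\theta^{2n}n(n-1)^n\Lambda^{1-n}.
\]
Since $\theta\in(1,2)$ was arbitrary, the proposition follows.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

\begin{proof}[Proof of Theorem \ref{thm1}]
(i) Let $p=1+1/\Lambda\in(1,2)$, so that $d=n-p$. A set of finite $\cH^{n-p}$ measure has zero $p$-capacity \cite[Theorem 2.27]{HKM}. For a set of zero $p$-capacity there is a $p$-superharmonic function $u\not\equiv\infty$ in $\bR^n$ which is infinite on the set \cite[Theorem 10.1]{HKM}. Take such a $u$ for $E$. After adding a constant, $u\ge0$ in a ball containing $E$. It remains to check that $u\in S$.

If not, some $\phi\in C^2$ touches $u$ from below at a point $x_0$, and $\cM(D^2\phi(x_0))>0$. We subtract a small multiple of $|x-x_0|^2$ from $\phi$. Then, for a small ball $B$ centered at $x_0$, we have $\cM(D^2\phi)>0$ in $B$ and $\min_{\partial B}(u-\phi)>0$. For $\delta>0$ the matrix
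\[
I-(2-p)\frac{D\phi\otimes D\phi}{\delta+|D\phi|^2}
\]
has its eigenvalues in $[1/\Lambda,1]$. Therefore $\operatorname{div}\big((\delta+|D\phi|^2)^{(p-2)/2}D\phi\big)\ge0$ in $B$. Letting $\delta\to0$, we see that $\phi$ is a weak subsolution of the $p$-Laplace equation. The comparison principle for that equation \cite[Chapter 7]{HKM} gives $u-\phi\ge\min_{\partial B}(u-\phi)>0$ in $B$, which is false at $x_0$. So $E$ is polar. By Lemma \ref{basic} (iii) it has no regular points.

(ii) Take integers $m_k\ge m_0$, $k\ge1$. In the notation of Proposition \ref{renew}, set
\[
C_k=\bigcap_{l>k}T_{m_{k+1}}\cdots T_{m_l}[0,1],\qquad r_k=\rho(m_1)\cdots\rho(m_k),
\]
and $E=C_0\times\{0\}\times[0,1]^{n-2}$. The intersections are decreasing. So Proposition \ref{renew} and Lemma \ref{basic} (iv) give $\kappa(C_k)\ge\kappa_0$ for all $k\ge0$. The set $C_0$ is the union of $m_1\cdots m_k$ translates of $r_kC_k$.

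Let $x=(x_1,0,y)\in E$ and $k\ge1$. Let $\alpha+r_kC_k$ be the translate containing $x_1$, and let $y'$ be the point of $[r_k,1-r_k]^{n-2}$ nearest to $y$. Then $z=(\alpha,0,y')$ satisfies $|z-x|\le nr_k$ and $\kappa(E;z,r_k)\ge\kappa_0$. By Lemma \ref{barrier},
\[
\kappa(E;x,r)\ge c\kappa_0(r_k/r)^\sigma\qquad\text{for }r\ge(n+1)r_k .
\]
Lemma \ref{basic} shows that every point of $E$ is regular and that $E$ is not polar. If $m_k=m$ is constant, the same inequality shows that $E$ is uniformly regular.

Finally, $E$ is covered by $m_1\cdots m_k\lceil1/r_k\rceil^{n-2}$ cubes of side $r_k$. Hence
\[
\dim E\le n-2+\liminf_{k\to\infty}\frac{\sum_{i\le k}\log m_i}{\sum_{i\le k}\big(\frac\Lambda{\Lambda-1}\log m_i-\log A\big)} .
\]
For a large constant $m$ the right side is less than a given $s>d$. If $m_k\to\infty$, it equals $n-2+(\Lambda-1)/\Lambda=d$, and then $\dim E=d$ by (i).
\end{proof}

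\begin{proof}[Proof of Theorem \ref{thm2}]
Part (i) is Lemma \ref{growth} after scaling.

(ii) By (i) and Lemma \ref{basic} (ii), each irregular point of $F$ belongs to one of the sets
\[
F_j=\{x\in F:\cH^s_\infty(F\cap\bar B_r(x))\le r^s/2\text{ for all }r\le1/j\}.
\]
Let $X\subset F_j$ have diameter at most $1/j$. If $X=\bigcup_iX_i$, then
\[
\cH^s_\infty(X)\le\sum_i\cH^s_\infty(X_i)\le\frac12\sum_i(\diam X_i)^s .
\]
Taking the infimum gives $\cH^s_\infty(X)\le\frac12\cH^s_\infty(X)$, so $\cH^s_\infty(X)=0$. Hence $\dim F_j\le s$. This holds for every $s\in(n-2\eps,n]$, which proves (ii).

(iii) By (i) there is $\kappa_1=\kappa_1(n,\Lambda,s,\theta_0)\in(0,1/2]$ such that $\kappa(\bR^n\setminus\Omega;x,r)\ge\kappa_1$ for $x\in\partial\Omega$ and $r\le\diam\Omega$. Let $\beta_0=-\log_2(1-\kappa_1)\le1$. For $\beta<\beta_0$ choose $\eta\in(0,1)$ with
\[
\eta^\beta+(1-\kappa_1)2^\beta<1 .
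\]
We may assume that $M_0:=\|\varrho^{2-\beta}f\|_{L^\infty(\Omega)}$ is finite. Fix $\delta>0$ and suppose that $M:=\sup_\Omega\varrho^{-\beta}(v-\delta)$ is positive. It is then attained at some $x_0\in\Omega$. Let $r=\varrho(x_0)$, and take $y_0\in\partial\Omega$ with $|x_0-y_0|=r$.

The function $z=(v-\delta-(\eta r)^\beta M)_+$ vanishes where $\varrho\le\eta r$. Extend it by zero outside $\Omega$. Then $-z\in S_K(\bR^n)$ with $K=M_0(\eta r)^{\beta-2}$. Indeed, this follows from the equation where $z>0$, and $-z$ has a maximum at every other point. The function
\[
u=(2r)^\beta M-z+\frac K{2n}\big(4r^2-|x-y_0|^2\big)
\]
is a nonnegative element of $S(B_{2r}(y_0))$, and $u\ge(2r)^\beta M$ outside $\Omega$. After normalizing and truncating $u$, the definition of $\kappa$ gives $u(x_0)\ge\kappa_1(2r)^\beta M$. Since $z(x_0)=(1-\eta^\beta)r^\beta M$, we obtain
\[
\big(1-\eta^\beta-(1-\kappa_1)2^\beta\big)M\le\eta^{\beta-2}M_0 .
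\]
Let $\delta\to0$, and repeat the argument for $-v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
All points of a polar set are irregular. So Theorem \ref{thm2} (ii) gives $d^*\le n-2\eps$.

For the lower bound, use the bump \eqref{radial} with $a=(n-1)\Lambda$. Since $a>1$, we have $R\ge2T^{-1/2}$ for large $T$. Lemma \ref{cantor} applies to the single ball $B_R$, with $v=T^{-n/(a+1)}$. Letting $T\to\infty$ gives $d^*\ge n-2n/(a+1)$. This proves \eqref{bounds}.

The two exact values follow from Lemma \ref{lemA} (ii) and (iii). For $n=2$, \eqref{asymp} is immediate from the exact value. For $n\ge3$ it follows from the upper bound in \eqref{bounds}, Lemma \ref{lemA} (iv), and Proposition \ref{large}.
\end{proof}

\appendix
\section{The exponent $\eps(n,\Lambda)$}

\begin{lemma}\label{lemA}
(i) Each $\eps_k$ is well defined. The function $P_k-1$ changes sign once on $(0,1)$, from positive to negative. For $p\in(0,1)$,
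\[
p\int_0^1(P_k-1)y^{-p-1}\,dy<1\quad\text{if and only if}\quad p<\eps_k .
\]

(ii) We have $\eps_1=n/((n-1)\Lambda+1)$ and $n-2\eps<\sigma$.

(iii) If $n=2$, or if $n=3$ and $\Lambda\le4$, then $\eps=\eps_1$.

(iv) As $\Lambda\to\infty$, $\Lambda^{n-1}\eps\to n(n-1)^n$.
\end{lemma}

\begin{proof}
(i) We have $P_k(0)=1$, $P_k(1)=0$, and
\[
P_k'(y)=na_k(1+a_ky)^{k-1}(1-y)^{n-k-1}(y_k-y),\qquad y_k:=\frac{k(\Lambda-1)}{n\Lambda}\in(0,1).
\]
This gives the claim about signs. It also shows that $\int_0^1P_k'(y)(y/y_k)^{-p}\,dy$ is strictly increasing in $p$. This integral equals $-1$ at $p=0$ and tends to $\infty$ as $p\to1$, so it has a unique zero. Integration by parts gives
\[
p\int_0^1(P_k-1)y^{-p-1}\,dy=1+\int_0^1P_k'\,y^{-p}\,dy,
\]
and the last claim follows.

(ii) For $p=\eps_k$, the number $y_k$ is the mean of $y$ with respect to the weight $(1+a_ky)^{k-1}(1-y)^{n-k-1}y^{-p}$ on $(0,1)$. Removing the nondecreasing first factor cannot increase the mean, and it leaves a beta distribution. So $y_k\ge(1-p)/(1-p+n-k)$, that is,
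\[
1-\eps_k\le\frac{k(n-k)(\Lambda-1)}{(n-k)\Lambda+k},
\]
with equality for $k=1$. This gives the value of $\eps_1$. The right side is less than $n(\Lambda-1)/4$. Hence $n-2\eps<n-2+\frac n2(\Lambda-1)\le\sigma$.

(iii) Only $n=3$ needs a proof. Here $P_2=(1+\Lambda y/2)^2(1-y)$, and
\[
\int_0^1P_2'\,y^{-p}\,dy=\frac{-(2-p)(3-p)+\Lambda p(3-p)+\frac14\Lambda^2p(1-p)}{(1-p)(2-p)(3-p)} .
\]
At $p=\eps_1=3/(2\Lambda+1)$ the numerator equals $\frac32\Lambda(\Lambda-1)(\Lambda-4)(2\Lambda+1)^{-2}$. So $\eps_1\le\eps_2$ when $\Lambda\le4$.

(iv) Let $p=b\Lambda^{1-n}$ with $b>0$ fixed. As $\Lambda\to\infty$, the polynomial $\Lambda^{1-n}(P_k-1)/y$ converges uniformly on $[0,1]$. Its limit is $0$ if $k\le n-2$, and $(n-1)^{1-n}y^{n-2}(1-y)$ if $k=n-1$. Therefore $p\int_0^1(P_k-1)y^{-p-1}\,dy$ tends to $0$ in the first case and to $b/(n(n-1)^n)$ in the second. The claim now follows from (i).
\end{proof}

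\begin{thebibliography}{99}

\bibitem{ASS} S. N. Armstrong, L. Silvestre, and C. K. Smart, \emph{Partial regularity of solutions of fully nonlinear, uniformly elliptic equations}, Comm. Pure Appl. Math. \textbf{65} (2012), 1169--1184.

\bibitem{AFS} K. Astala, D. Faraco, and L. Sz\'ekelyhidi, Jr., \emph{Convex integration and the $L^p$ theory of elliptic equations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{7} (2008), 1--50.

\bibitem{Ba} P. Bauman, \emph{A Wiener test for nondivergence structure, second-order elliptic equations}, Indiana Univ. Math. J. \textbf{34} (1985), 825--844.

\bibitem{CC} L. A. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc. Colloq. Publ., vol. 43, 1995.

\bibitem{CDK} S. Cho, H. Dong, and D. Kim, \emph{Boundary value problems for parabolic operators in a time-varying domain}, arXiv:1312.2104.

\bibitem{CS} S. Cho and M. Safonov, \emph{H\"older regularity of solutions to second-order elliptic equations in nonsmooth domains}, Bound. Value Probl. (2007), Art. ID 57928.

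\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen, and O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Oxford University Press, 1993.

\bibitem{KS} N. V. Krylov and M. V. Safonov, \emph{A certain property of solutions of parabolic equations with measurable coefficients}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{44} (1980), 161--175.

\bibitem{Lab} D. A. Labutin, \emph{Removable singularities for fully nonlinear elliptic equations}, Arch. Ration. Mech. Anal. \textbf{155} (2000), 201--214.

\bibitem{La} E. M. Landis, \emph{Second order equations of elliptic and parabolic type}, Transl. Math. Monogr., vol. 171, Amer. Math. Soc., 1998.

\bibitem{LL} K.-A. Lee and S.-C. Lee, \emph{The Wiener criterion for fully nonlinear elliptic equations}, arXiv:2301.00960.

\bibitem{Lin} F.-H. Lin, \emph{Second derivative $L^p$-estimates for elliptic equations of nondivergent type}, Proc. Amer. Math. Soc. \textbf{96} (1986), 447--451.

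\bibitem{Lio} P.-L. Lions, \emph{A remark on Bony maximum principle}, Proc. Amer. Math. Soc. \textbf{88} (1983), 503--508.

\bibitem{LSW} W. Littman, G. Stampacchia, and H. F. Weinberger, \emph{Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa (3) \textbf{17} (1963), 43--77.

\bibitem{Mi} K. Miller, \emph{Exceptional boundary points for the nondivergence equation which are regular for the Laplace equation---and vice-versa}, Ann. Scuola Norm. Sup. Pisa (3) \textbf{22} (1968), 315--330.

\bibitem{Mo} C. Mooney, \emph{A proof of the Krylov--Safonov theorem without localization}, Comm. Partial Differential Equations \textbf{44} (2019), 681--690.

\bibitem{NT} T. M. Nascimento and E. V. Teixeira, \emph{Sharp Hessian integrability for fully nonlinear elliptic supersolutions in low dimensions}, arXiv:2609.06817.

\end{thebibliography}

\end{document}
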